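\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\tV}{\widetilde V}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ran}{\operatorname{Ran}}

\title[Heat kernels and arbitrary ends]{Heat kernel estimates on manifolds with arbitrary ends and mixed boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the heat kernel of a weighted manifold with finitely many ends and mixed boundary condition, above and below, in terms of the Dirichlet heat kernels of the ends. Nothing is assumed about the geometry of the ends at infinity, and the Dirichlet boundary may be empty. As applications, we extend the main theorem of Dautenhahn and Saloff-Coste to parabolic manifolds and to cylindrical ends with Dirichlet boundary, and we prove a conjecture of Grigor'yan, Ishiwata and Saloff-Coste without its hypothesis on annuli. The proof rests on a comparison of spectral projections.
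\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $M=M_1\#\cdots\#M_k$ be a connected sum of Harnack manifolds, that is, of complete weighted manifolds satisfying the two-sided Li--Yau estimate. Grigor'yan and Saloff-Coste \cite{GS5} found matching heat kernel bounds when $M$ is non-parabolic and its parabolic summands have relatively connected annuli (RCA). Dautenhahn and Saloff-Coste \cite[Theorem 4.4]{DS} then allowed Dirichlet condition on a part $\partial\Omega$ of the boundary. They assume that $\partial\Omega$ is non-empty and regular, and that each end of $\Omega=M\setminus\partial\Omega$ is a uniform domain in $M_i$.

Two basic situations escape these results. The first is the parabolic case, where $\partial\Omega=\emptyset$. Let $V_i(r)$ be the volume of the ball of radius $r$ about a fixed point of $M_i$, and put $h_i(r)=1+\int_1^r s\,ds/V_i(s)$. Grigor'yan, Ishiwata and Saloff-Coste \cite[Section 2.4]{GIS3} conjectured that, for a fixed point $o$ and under (RCA) on the parabolic summands,
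\begin{equation}\label{conj}
p(t,o,o)\approx\frac{\min_i h_i(\sqrt t)^2}{\min_i V_i(\sqrt t)\,h_i(\sqrt t)^2}.
\end{equation}
For parabolic $M$ they proved this under regularity and ordering conditions on the $V_i$. The second situation is an end as simple as a planar half-strip with Dirichlet condition on a side. It is not uniform, and \cite{DS} points out that its method does not apply to it.

In this paper we drop all hypotheses on the geometry of the ends at infinity. Let $p_U$ be the Dirichlet heat kernel of the union of the ends, fix a point $o_i$ in each end, and set
\[
\nu(t)=\sum_i p_U(1+t,o_i,o_i),\quad m(t)=\int_0^t s\nu(s)\,ds,\quad \psi(t)=\frac{m(t)}t+\int_t^\infty\nu(s)\,ds .
\]
Theorem \ref{central} says that, for $t\ge1$,
\[
p(t,o,o)\asymp
\begin{cases}
\nu(ct)&\text{if $\Omega$ is non-parabolic},\\[1ex]
\dfrac{\nu(ct)}{\psi(t)^2}+\dfrac1{m(t)}\exp\Big(-c\,\dfrac{t\psi(t)}{m(t)}\Big)&\text{if $\Omega$ is parabolic},
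\end{cases}
\]
where $c$ takes different values in the upper and lower bounds. Theorem \ref{gluing} extends this to all pairs of points, in the same generality.

We draw two consequences. Corollary \ref{GIS} proves \eqref{conj} for every connected sum of Harnack manifolds, without (RCA). Theorem \ref{explicit} gives explicit bounds for all $t\ge1$ and $x,y\in\Omega$ when each end is either as in \cite{DS} or a half-cylinder, whether or not $\partial\Omega$ is empty. In particular it covers the planar domains with conic ends that motivate \cite{DS}, now for all apertures including zero and for every assignment of boundary conditions to the sides.

\subsection{Description of the Method}
The proofs in \cite{GS5,DS} use an $h$-transform to make every end a non-parabolic Harnack manifold. This is impossible in both situations above. We instead compare the low-frequency spectral subspace of $\Omega$ with that of its ends. This settles the non-parabolic case. A parabolic manifold is made non-parabolic by a small killing potential, and a second comparison removes the potential.

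Section \ref{setup} fixes the setting. Section \ref{centre} estimates the heat kernel at a central point, Section \ref{global} treats arbitrary points, and Section \ref{exs} gives examples. Appendix \ref{local} contains the local estimates, and Appendix \ref{earlier} discusses related work and the origin of the tools.

\section{Set-up and notation}\label{setup}

\subsection{The underlying manifold $M$}
Let $M$ be a connected weighted Riemannian manifold with boundary $\delta M$, measure $\mu$ and weighted Laplacian $\Delta$. The metric and the weight are smooth on $M^\bullet=M\setminus\delta M$. Corners are allowed: each point of $\delta M$ is only required to have a neighborhood which is bi-Lipschitz to a Euclidean half-ball and on which the weight is bounded above and below.

The norm and inner product of $L^2(\mu)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Constants $c,C$ may depend on all the fixed geometric data, but never on $t,x,y$. We write $f\approx g$ if $cg\le f\le Cg$. We write $f\asymp g$ if, in addition, the constant $c$ appearing inside $g$ may differ in the two bounds.

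\subsection{Our main objects of study}
Let $\partial\Omega$ be any closed subset of $\delta M$, possibly empty, and let $\Omega=M\setminus\partial\Omega$. For open $V\subset\Omega$, let $W_0^1(V)$ be the closure in $W^1$ of the Lipschitz functions with compact support in $V$. The form $\int|\nabla f|^2d\mu$ on $W^1_0(V)$ has generator $\Delta_V$ and heat kernel $p_V$, which we extend by zero. The kernel $p=p_\Omega$ has Dirichlet condition on $\partial\Omega$ and Neumann condition on the rest of $\delta M$.

Let $\lambda_0\ge0$ be the bottom of the spectrum of $-\Delta_\Omega$. Fix $\lambda_*\in[0,\lambda_0]$ and set
\[
L=-\Delta_\Omega-\lambda_*,\quad L_V=-\Delta_V-\lambda_*,\quad \bar p=e^{\lambda_*t}p,\quad \bar p_V=e^{\lambda_*t}p_V,\quad P_t=e^{-tL}.
\]
The main case is $\lambda_*=0$. The choice $\lambda_*=\lambda_0$ yields exact exponential rates when $\lambda_0>0$.

\subsection{Finitely many ends}
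Let $K\subset M$ be compact with non-empty interior, and suppose that $M\setminus K$ has components $E_1,\dots,E_k$, $k\ge1$. We assume that each $\overline{E_i}$ is a manifold with boundary in the above sense, whose boundary contains $\overline{E_i}\setminus E_i$. Put $U_i=\Omega\cap E_i$ and $U=\bigcup_iU_i$.

Fix points $o_i\in E_i\cap M^\bullet$ and a small closed ball $B_0\subset M^\bullet$, with center $o$, in the interior of $K$. Fix a smooth function $\chi\ge0$, $\chi\not\equiv0$, supported in $B_0$. For $t\ge0$ define
\[
\gamma(t)=\bar p(1+t,o,o),\quad \Gamma(t)=\int_0^t\gamma,\quad \nu_i(t)=\bar p_U(1+t,o_i,o_i),\quad \nu=\sum_i\nu_i .
\]
We call $L$ \emph{parabolic} if $\Gamma(\infty)=\infty$. For $\lambda_*=0$ this is the usual notion.

Let $T$ be one of the non-negative operators $L$, $L+\chi$, $L_{U_i}$, and let $\ell$ be the kernel of $e^{-tT}$. Let $\ell_0(t)$ be $\ell(1+t,o,o)$ in the first two cases and $\nu_i(t)$ in the third. As the Laplace transform of a finite measure on $[0,\infty)$, $\ell_0$ is non-increasing and log-convex. Hence $\ell_0(t+1)\approx\ell_0(t)$ and $\ell_0(t)\ge ce^{-Ct}$. Lemma \ref{carleson}, applied in $M$ or in $\overline{E_i}$, now gives the following facts for any compact $S\subset M$ and all $t\ge0$.
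\begin{itemize}
\item[(L1)] $\ell(1+t,x,y)\le C\ell_0(t)$ for $x,y\in S$. For $T=L$ or $L+\chi$, the reverse inequality holds if $S\subset M^\bullet$.
\item[(L2)] $\langle\chi,e^{-tT}\chi\rangle\approx\ell_0(t)$ for $T=L$ or $L+\chi$.
\item[(L3)] If $0<\Lambda\le1$ and $v\in\Ran\mathbf 1_{[0,\Lambda]}(T)$, then $\sup_S v^2\le Ce^{\Lambda t}\ell_0(t)\|v\|^2$.
\end{itemize}
For (L3), write $v=e^{-(1+t)T/2}v'$ with $\|v'\|^2\le e^{\Lambda(1+t)}\|v\|^2$, and use Cauchy--Schwarz and (L1).

\section{The Heat Kernel at a Central Point}\label{centre}

\subsection{The central estimate}
For $t>0$ set
\[
m(t)=\int_0^ts\nu(s)\,ds,\qquad \psi(t)=\int_0^\infty\min\{1,s/t\}\,\nu(s)\,ds,\qquad \theta(t)=\frac{t\psi(t)}{m(t)}\ge1 .
\]

\begin{thm}\label{central}
The following hold for $t\ge1$.
\begin{itemize}
\item[(i)] If $L$ is non-parabolic, then $c\nu(t)\le\gamma(t)\le C\nu(ct)$.
\item[(ii)] If $L$ is parabolic, then $\Gamma(t)\approx1/\psi(t)$ and
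\[
\gamma(t)\asymp\frac{\nu(ct)}{\psi(t)^2}+\frac{e^{-c\theta(t)}}{m(t)} .
\]
\end{itemize}
\end{thm}

Both upper bounds come from the next lemma, a version for quadratic forms of the $\sin\Theta$ theorem of Davis and Kahan \cite{DK}.

\begin{lem}\label{angle}
Let $T\ge0$ be self-adjoint with form $(\E,\F)$, and let $\Pi$ be an orthogonal projection with $\Pi\F\subset\F$. Suppose that $\lambda,\beta>0$ satisfy
\[
2\lambda\|w\|^2\le\E(w),\qquad |\E(\Pi v,w)|\le\beta\|v\|\,\E(w)^{1/2}
\]
for all $v,w\in\F$ with $\Pi w=0$. Then $\E(v-\Pi v)\le4\beta^2\|v\|^2$ for all $v\in\Ran\mathbf 1_{[0,\lambda]}(T)$.
\end{lem}

\begin{proof}
Let $v$ be a unit vector in this range and $w=v-\Pi v$. Then
\[
\E(w)=\langle(1-\Pi)Tv,w\rangle-\E(\Pi v,w).
\]
So $\E(w)\le(\sqrt{\lambda/2}+\beta)\E(w)^{1/2}$, and the supremum $\alpha$ of $\E(w)^{1/2}$ over such $v$ is finite. The vector $Tv$ lies in the same range and has norm at most $\lambda$. Therefore $\|(1-\Pi)Tv\|\le\lambda\alpha/\sqrt{2\lambda}$, while $\|w\|\le\alpha/\sqrt{2\lambda}$. The identity now gives $\alpha^2\le\alpha^2/2+\beta\alpha$.
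\end{proof}

We apply the lemma to the spectral function
\[
\N_T(\lambda)=\|\mathbf 1_{[0,\lambda]}(T)\chi\|^2=\sup\{\langle v,\chi\rangle^2: v\in\Ran\mathbf 1_{[0,\lambda]}(T),\ \|v\|=1\}.
\]
For every $c_1>0$ it satisfies
\begin{equation}\label{laplace}
\langle\chi,e^{-tT}\chi\rangle=c_1t\int_0^\infty e^{-c_1\Lambda t}\N_T(c_1\Lambda)\,d\Lambda .
\end{equation}

\subsection{The non-parabolic case}
Part (i) of Theorem \ref{central} is the case $T=L$ of the following statement.

\begin{prop}\label{transient}
Let $T=L$ or $T=L+\chi$, and assume $\int_0^\infty\ell_0<\infty$. Then $c\nu(t)\le\ell_0(t)\le C\nu(ct)$ for all $t\ge0$.
\end{prop}

\begin{proof}
Let $\E$ be the form of $T$ on $\F=W_0^1(\Omega)$. Since $\chi$ vanishes on $U$, the restriction of $\E$ to $W_0^1(U)$ is the form of $L_U$. Thus $\ell\ge\bar p_U$, and (L1) gives the lower bound.

\emph{Step 1 (Local coercivity):} If $f\in L^2$ is supported in a compact set $S$, then (L1) gives $\langle f,(T+\varepsilon)^{-1}f\rangle\le C_S\|f\|^2$ for all $\varepsilon>0$. By duality,
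\begin{equation}\label{hardy}
\|w\|_{L^2(S)}^2\le C_S\,\E(w),\qquad w\in\F .
\end{equation}
Choose Lipschitz functions $\eta,\tilde\eta\ge0$ with $\eta^2+\tilde\eta^2=1$, such that $\eta$ has compact support and equals $1$ near $K$. Put $\zeta=1-\eta$. The localization identity
\[
\E(\eta w)+\E(\tilde\eta w)=\E(w)+\int(|\nabla\eta|^2+|\nabla\tilde\eta|^2)w^2\,d\mu
\]
and \eqref{hardy} give $\E(\eta w)\le C\E(w)$. Hence
\begin{equation}\label{cut}
\|\eta w\|_{W^1}^2+\E(\zeta w)\le C\E(w).
\end{equation}
Note that $\zeta w\in W_0^1(U)$.

\emph{Step 2 (The hypotheses of Lemma \ref{angle}):} Let $0<\Lambda\le1$ and $\Pi=\mathbf 1_{[0,\Lambda]}(L_U)$, extended by zero on $L^2(K)$. Let $w\in\F$ with $\Pi w=0$. Then $w=(1-\Pi)\eta w+(1-\Pi)\zeta w$, so
\[
\|w\|\le\|\eta w\|+\Lambda^{-1/2}\E(\zeta w)^{1/2}\le C\Lambda^{-1/2}\E(w)^{1/2}.
\]
This is the first hypothesis, with $\lambda=c_1\Lambda$ for a fixed $c_1>0$.

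Next let $z=\Pi v$. Since $L_Uz\in\Ran\Pi$ is orthogonal to $w$,
\[
\E(z,w)=\E(z,\eta w)+\langle L_Uz,\zeta w\rangle=\E(z,\eta w)-\langle L_Uz,\eta w\rangle .
\]
Let $S$ be a compact neighborhood of $\supp\eta$. By (L3), the squared $L^2(S)$ norms of $z$ and $L_Uz$ are at most $Ce^{\Lambda s}\nu(s)\|v\|^2$, for every $s\ge0$. Caccioppoli's inequality gives the same bound for $\int_{\supp\eta}|\nabla z|^2d\mu$. By \eqref{cut}, the second hypothesis holds with $\beta^2=Ce^{\Lambda s}\nu(s)$.

\emph{Step 3 (Conclusion):} We have $\langle v,\chi\rangle=\langle v-\Pi v,\chi\rangle$. So Lemma \ref{angle} and \eqref{hardy} give $\N_T(c_1\Lambda)\le Ce^{\Lambda s}\nu(s)$ for $\Lambda\le1$. Take $s=c_1t/2$, and use $\N_T\le\|\chi\|^2$ for $\Lambda>1$. Then \eqref{laplace} and (L2) give
\[
\ell_0(t)\le C\nu(c_1t/2)+Ce^{-c_1t}.
\]
The last term is at most $C\nu(ct)$, because $\nu(s)\ge ce^{-Cs}$.
\end{proof}

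\subsection{The parabolic case}

\begin{proof}[Proof of Theorem \ref{central}(ii)]
Write $G_\lambda=(L+\lambda)^{-1}$ and $g(\lambda)=\langle\chi,G_\lambda\chi\rangle$. By (L2) and monotonicity of $\gamma$, we have $g(1/t)\approx\Gamma(t)$ for $t\ge1$. In particular $g(0+)=\infty$.

We may assume $\lambda_*=0$. Indeed, by the local Harnack and Caccioppoli inequalities, $G_\lambda\chi/g(\lambda)$ converges along a sequence $\lambda\to0$ to a positive weak solution $h$ of $\Delta h+\lambda_*h=0$ in $\Omega$. Multiplication by $h$ identifies $L$ with minus the Laplacian of $(\Omega,h^2\mu)$, and changes kernels by the factor $h(x)h(y)$. This is harmless on $B_0$, the only place where we use local estimates.

Thus $P_t$ is a recurrent Markov semigroup, and so $P_t1=1$. Normalize $\chi$ so that $\int\chi\,d\mu=1$. Let $\E$ be the form of $L$, and write
\[
P_t^\chi=e^{-t(L+\chi)},\qquad n(t)=\langle\chi,P^\chi_t\chi\rangle=\int e^{-st}\varrho(ds),
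\]
where $\varrho$ is the spectral measure of $L+\chi$ at the vector $\chi$.

\emph{Step 1 (Resolvents):} Let $R_\lambda=(L+\chi+\lambda)^{-1}$ and $f_\lambda=R_\lambda\chi$. Applying $G_\lambda=R_\lambda+R_\lambda\chi G_\lambda$ to the constant $\lambda$ gives $1=\lambda R_\lambda1+f_\lambda$. Hence $0\le f_\lambda\le1$, and
\[
\Psi(\lambda):=1-\langle\chi,f_\lambda\rangle=\lambda\int f_\lambda\,d\mu .
\]
For $\lambda\le1$, (L1) gives $1+G_\lambda\chi\approx g(\lambda)$ on $B_0$. Applying the same identity to $\chi$, we get
\begin{equation}\label{Gf}
G_\lambda\chi=R_\lambda\big(\chi(1+G_\lambda\chi)\big)\approx g(\lambda)f_\lambda\quad\text{on all of }\Omega .
\end{equation}
Integrating over $\Omega$ gives $g(\lambda)\Psi(\lambda)\approx1$. So $\Psi(0+)=0$, that is, $\int_0^\infty n=\int s^{-1}\varrho(ds)=1$. Consequently
\begin{equation}\label{Psi}
\Psi(\lambda)=\int_0^\infty(1-e^{-\lambda s})n(s)\,ds=\int\frac{\lambda\,\varrho(ds)}{s(s+\lambda)} .
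\end{equation}
Proposition \ref{transient} applies to $L+\chi$ and gives $c\nu(s)\le n(s)\le C\nu(cs)$. A change of variables then shows that
\begin{equation}\label{same}
\Psi(1/t)\approx\psi(t),\qquad \int_0^tsn(s)\,ds\approx m(t).
\end{equation}
In particular $\Gamma\approx1/\psi$.

\emph{Step 2 (Lower bound):} Let $\lambda=1/t$ and $f=f_\lambda$. By \eqref{Gf}, $f\le C\psi(t)G_\lambda\chi$. Since $s\mapsto\langle\chi,P_s\chi\rangle$ is non-increasing,
\begin{equation}\label{test}
\langle f,P_tf\rangle\le C\psi(t)^2\int_0^\infty se^{-\lambda s}\langle\chi,P_{t+s}\chi\rangle\,ds\le Ct^2\psi(t)^2\gamma(t).
\end{equation}
We bound the left side from below in two ways. First,
\[
\langle f,P_tf\rangle\ge\langle f,P^\chi_tf\rangle=\int_0^\infty se^{-\lambda s}n(t+s)\,ds\ge ct^2\nu(2t).
\]
Second, $\|f\|^2=\int_0^\infty se^{-\lambda s}n(s)\,ds\ge cm(t)$, and
\[
\E(f)=\langle\chi-\chi f-\lambda f,f\rangle\le\langle\chi,1-f\rangle=\Psi(\lambda).
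\]
Jensen's inequality for the spectral measure of $f$ gives
\[
\langle f,P_tf\rangle\ge\|f\|^2\exp\big(-t\E(f)/\|f\|^2\big)\ge cm(t)e^{-C\theta(t)} .
\]
As $t\psi=\theta m$, these two bounds and \eqref{test} prove the lower bound.

\emph{Step 3 (Good frequencies):} For $\Lambda>0$ put
\[
B=\int_{[0,\Lambda]}\frac{\varrho(ds)}s\le1,\qquad A=\int_{(\Lambda,\infty)}\frac{\varrho(ds)}{s^2}.
\]
By \eqref{Psi}, $\Psi(\Lambda)\le B+\Lambda A$. Call $\Lambda$ \emph{good} if $\Lambda\le1$ and $B\ge2\Lambda A$. We claim that there is $c_1\in(0,1)$ such that, for all good $\Lambda$ and all $s\ge0$,
\begin{equation}\label{good}
\N_L(c_1\Lambda)\le Ce^{\Lambda s}\,n(s)/\Psi(\Lambda)^2 .
\end{equation}

Let $\Pi=\mathbf 1_{[0,\Lambda]}(L+\chi)$. Let $w\in W^1_0(\Omega)$ with $\Pi w=0$, and put $\bar w=\langle w,\chi\rangle$. By Cauchy--Schwarz,
\[
\bar w^2\le\Big(\E(w)+\int\chi w^2d\mu-\frac\Lambda2\|w\|^2\Big)\int_{(\Lambda,\infty)}\frac{\varrho(ds)}{s-\Lambda/2}.
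\]
For $s>\Lambda$ we have $(s-\Lambda/2)^{-1}\le s^{-1}+\Lambda s^{-2}$. So the last integral is at most $1-B+\Lambda A\le1-B/2\le(1+B/2)^{-1}$. The Poincar\'e inequality on $B_0$ gives $\int\chi w^2d\mu\le\bar w^2+C_P\E(w)$. Combining these, the terms $\bar w^2$ cancel and we obtain
\begin{equation}\label{coercive}
\frac B2\,\bar w^2+\frac\Lambda2\|w\|^2\le(1+C_P)\E(w).
\end{equation}
This gives the first hypothesis of Lemma \ref{angle} for $T=L$, with $\lambda=c_1\Lambda$ and $c_1=1/(4+4C_P)$. It also gives $\int\chi w^2d\mu\le C\E(w)/B$.

The functions $\Pi v$ and $w$ are orthogonal for the form of $L+\chi$, so
\[
\E(\Pi v,w)=-\int\chi\,w\,\Pi v\,d\mu .
\]
By (L2) and (L3), $\int\chi(\Pi v)^2d\mu\le Ce^{\Lambda s}n(s)\|v\|^2$. The second hypothesis therefore holds with $\beta^2=Ce^{\Lambda s}n(s)/B$. For a unit vector $v\in\Ran\mathbf 1_{[0,c_1\Lambda]}(L)$, the lemma and \eqref{coercive} now give
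\[
\langle v,\chi\rangle^2\le2\int\chi(\Pi v)^2d\mu+\frac CB\,\E(v-\Pi v)\le\frac{Ce^{\Lambda s}n(s)}{B^2}.
\]
Since $\Psi(\Lambda)\le3B/2$, this proves \eqref{good}.

\emph{Step 4 (Upper bound):} Fix $t\ge1$ and $\Lambda\ge1/t$. If $\Lambda$ is good, then \eqref{good} with $s=c_1t/2$, together with $\Psi(\Lambda)\ge\Psi(1/t)$, gives
\[
e^{-c_1\Lambda t/2}\N_L(c_1\Lambda)\le C\nu(ct)/\psi(t)^2 .
\]
Suppose $\Lambda$ is not good. We claim that $\theta(t)\le C\Lambda t$. If $\Lambda>1$, this holds because $\psi/m$ is non-increasing. Otherwise $B<2\Lambda A$, so $\psi(t)\le C\Psi(\Lambda)\le3C\Lambda A$. Also, because $\Lambda t\ge1$,
\[
m(t)\approx\int\Big(\int_0^{st}re^{-r}dr\Big)\frac{\varrho(ds)}{s^2}\ge cA .
\]
This proves the claim. Since $\N_L(\Lambda)\le2\Lambda g(\Lambda)\le2\Lambda g(1/t)\le C\Lambda/\psi(t)$, we get
\[
e^{-c_1\Lambda t/2}\N_L(c_1\Lambda)\le\frac{C\Lambda t\,e^{-c_1\Lambda t/2}}{t\psi(t)}\le\frac{Ce^{-c\theta(t)}}{m(t)} .
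\]
For $\Lambda<1/t$ use $\N_L(c_1\Lambda)\le\N_L(c_1/t)$. Inserting these bounds in \eqref{laplace} completes the proof.
\end{proof}

\subsection{Connected sums}
Here $\lambda_*=0$ and $\Omega=M=M_1\#\cdots\#M_k$. This means that $E_i$ is isometric, as a weighted manifold, to $M_i\setminus K_i$, where $K_i$ is compact with non-empty interior. Let $\gamma_i,\Gamma_i$ be the functions $\gamma,\Gamma$ of the manifold $M_i$. Recall that $M$ is parabolic if and only if every $M_i$ is (see \cite[Section 14]{GSurv}).

\begin{thm}\label{additive}
Assume that there are $\delta\in(0,1)$ and $N<\infty$ such that
\begin{equation}\label{poly}
c(s/t)^N\le\gamma_i(t)/\gamma_i(s)\le C(s/t)^\delta,\qquad 1\le s\le t,\quad 1\le i\le k .
\end{equation}
Then, for $t\ge1$,
\[
\nu_i(t)\approx\frac{\gamma_i(t)}{\Gamma_i(t)^2},\qquad \Gamma(t)\approx\min_i\Gamma_i(t),\qquad \frac{\gamma(t)}{\Gamma(t)^2}\approx\sum_i\frac{\gamma_i(t)}{\Gamma_i(t)^2}.
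\]
\end{thm}

\begin{proof}
\emph{Step 1 (Control of the second term):} Consider any parabolic manifold with ends for which
\begin{equation}\label{growth}
s\psi(s)\le C_1(s/t)^\delta\,t\psi(t),\qquad 1\le s\le t .
\end{equation}
Since $\psi$ is bounded, this extends to $0<s\le t$ after enlarging $C_1\ge1$. Put $\varepsilon=(2C_1\theta(t))^{-1/\delta}$. Then $m(\varepsilon t)\le\varepsilon t\psi(\varepsilon t)\le m(t)/2$, so
\[
m(t)\le2\int_{\varepsilon t}^ts\nu(s)\,ds\le t^2\nu(\varepsilon t).
\]
As $\psi^2/m=\theta^2m/t^2$, Theorem \ref{central}(ii) gives
\begin{equation}\label{nores}
c\nu(Ct)\le\frac{\gamma(t)}{\Gamma(t)^2}\le C\nu(ct)+Ce^{-c\theta(t)}\nu(\varepsilon t).
\end{equation}

\emph{Step 2 (One summand):} Put $F_i=\gamma_i/\Gamma_i^2$ on $[1,\infty)$ and $F_i=F_i(1)$ on $[0,1]$. It is non-increasing, and $F_i(2t)\approx F_i(t)$. We apply Theorem \ref{central} to $M_i$, which has the single end $E_i$, and write $\psi_i,\theta_i$ for its functions. If $M_i$ is non-parabolic, part (i) gives $\nu_i\approx\gamma_i\approx F_i$.

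If $M_i$ is parabolic, then $\psi_i\approx1/\Gamma_i$. From \eqref{poly} and $s\gamma_i(s)\le\Gamma_i(s)$ we get $\Gamma_i(t)\le C(t/s)^{1-\delta}\Gamma_i(s)$, which is \eqref{growth} for $\psi_i$. The left side of \eqref{nores} gives $\nu_i\le CF_i$. So the last term of \eqref{nores} is at most $Ce^{-c\theta_i}\theta_i^{C}F_i(t)$. When $\theta_i(t)$ exceeds a suitable constant, this term is absorbed and $F_i(t)\le C\nu_i(ct)$. Otherwise $\varepsilon$ is bounded below, and the same conclusion holds with a smaller $c$. Thus $\nu_i\approx F_i$.

\emph{Step 3 (The sum):} We now know that $\nu\approx\sum_iF_i$, so $\nu(2t)\approx\nu(t)$. If $M$ is non-parabolic, then $\Gamma\approx1\approx\min_i\Gamma_i$, and Theorem \ref{central}(i) finishes the proof. If $M$ is parabolic, then $\psi=\sum_i\psi_i\approx1/\min_i\Gamma_i$, and $\psi$ satisfies \eqref{growth}. The right side of \eqref{nores} is at most $C(1+e^{-c\theta}\theta^C)\nu(t)\le C\nu(t)$. Hence $\gamma/\Gamma^2\approx\nu$.
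\end{proof}

\begin{cor}\label{GIS}
The estimate \eqref{conj} holds for $t\ge1$ on every connected sum of non-compact Harnack manifolds.
\end{cor}

\begin{proof}
The Li--Yau estimate gives $\gamma_i(t)\approx1/V_i(\sqrt t)$ and $\Gamma_i(t)\approx h_i(\sqrt t)$. Volume doubling and reverse volume doubling, which hold on a non-compact Harnack manifold, give \eqref{poly}. Apply Theorem \ref{additive}.
\end{proof}

\section{Heat Kernel Estimates}\label{global}

\subsection{Arbitrary ends}
We return to the general setting of Section \ref{setup}. Let $\eta$ and $\zeta=1-\eta$ be as in the proof of Proposition \ref{transient}, and let $S=\supp\nabla\eta$. Choose a connected precompact open set $O\supset\supp\eta$ such that, for each $i$, the set $(S\cap E_i)\cup\{o_i\}$ lies in one component $O_i$ of $O\cap E_i$. Let $K^*$ be any compact set containing $O$.

Put $u_0(x)=p(1,x,o)$. This function describes the decay at the Dirichlet boundary inside $K^*$ (Lemma \ref{BHP}). To each $x\in\Omega$ we attach a measure on $[0,\infty)$:
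\[
q_x(ds)=\begin{cases}\bar p_U(s,x,o_i)\,ds,&x\in U_i\setminus K^*,\\ u_0(x)\,\delta_0(ds),&x\in K^* .\end{cases}
\]
In the first case $q_x(s)$ denotes the density. Functions of time are extended by zero to negative times, and $*$ is convolution in time.

\begin{thm}\label{gluing}
For all $t\ge1$ and $x,y\in\Omega$,
\begin{align*}
\bar p(t,x,y)&\le C\big[\bar p_U(t,x,y)+(q_x*\gamma*q_y)(t+\tfrac12)\big],\\
\bar p(t,x,y)&\ge c\big[\bar p_U(t,x,y)+(q_x*\gamma*q_y)(t-\tfrac12)\big].
\end{align*}
\end{thm}

\begin{proof}
Write $f\preceq g$ if for each $\tau\in(0,1]$ there is $C_\tau$, independent of $t,x,y$, such that $f(t)\le C_\tau g(t+\tau)$ for all real $t$. This relation is transitive, and it is preserved by convolution with non-negative functions. Let $j_x(t)=P_t\chi(x)$. For $x\notin K^*$, the Harnack inequality in $O$ gives
\begin{equation}\label{jx}
\bar p(\cdot,o,x)\preceq j_x\preceq\bar p(\cdot,o,x).
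\end{equation}

\emph{Step 1 (Upper bound outside $K^*$):} Let $x\in U_i\setminus K^*$. Lemma \ref{carleson} in $O_i$ gives $\|\bar p_U(s,x,\cdot)\|_S\le C_\tau q_x(s+\tau)$, where $\|\cdot\|_S$ is the norm defined in Appendix \ref{local}. Hence \eqref{green} with $\xi=\zeta$ yields, for $f\ge0$,
\[
P_tf(x)\le e^{-tL_U}(\zeta f)(x)+C_\tau\int_0^tq_x(t+\tau-s)\,\|P_sf\|_S\,ds .
\]
Take first $f=\chi$. Then $\zeta f=0$. Also $\|P_s\chi\|_S\le C\gamma(s)$, by Lemma \ref{carleson} and (L1) for $s\ge1$, and trivially for $s\le1$. Thus $j_x\preceq q_x*\gamma$.

Take next $f=\delta_y$ with $y\notin K^*$. Lemma \ref{carleson} in $O$ gives $\|P_sf\|_S\le C_\tau\bar p(s+\tau,o,y)$. With \eqref{jx} we obtain
\[
\bar p(\cdot,x,y)-\bar p_U(\cdot,x,y)\preceq q_x*j_y\preceq q_x*\gamma*q_y .
\]

\emph{Step 2 (Lower bound outside $K^*$):} Let $p^\chi$ be the kernel of $e^{-t(L+\chi)}$. Then $p^\chi\ge\bar p_U$, so the Harnack inequality in $O$ gives $q_x\preceq\inf_{z\in B_0}p^\chi(\cdot,x,z)$. Duhamel's formula gives
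\[
\bar p(t,x,y)\ge\int_0^t\!\!\int p^\chi(t-s,x,z)\chi(z)\,\bar p(s,z,y)\,d\mu(z)\,ds .
\]
Therefore $q_x*j_y\preceq\bar p(\cdot,x,y)$ for every $y\in\Omega$. Integrating against $\chi(y)\,d\mu(y)$ and using (L2), we get $q_x*\gamma\preceq j_x$. Hence $q_x*\gamma*q_y\preceq\bar p(\cdot,x,y)$ for $x,y\notin K^*$. The bound $\bar p\ge\bar p_U$ always holds.

\emph{Step 3 (Points of $K^*$):} For $y\notin K^*$, the previous steps and \eqref{jx} show that $\gamma*q_y\preceq\bar p(\cdot,o,y)\preceq\gamma*q_y$. Lemma \ref{BHP}, applied to $\bar p(\cdot,\cdot,y)$, then gives the theorem for $x\in K^*$. If $x,y\in K^*$, we apply that lemma in each variable and find $\bar p(t,x,y)\approx u_0(x)u_0(y)\gamma(t)$, as required.
\end{proof}

Theorems \ref{central} and \ref{gluing} together express $p$ through $p_U$, the local factor $u_0$, and the knowledge of whether $L$ is parabolic.

\subsection{Explicit estimates}
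Now take $\lambda_*=\lambda_0$. Assume that $\partial\Omega$, which may be empty, satisfies condition (*) of \cite{DS}: its components are hypersurfaces with boundary and form a locally finite family. Assume also that each end is of one of two types.
\begin{itemize}
\item[(H)] $E_i=M_i\setminus K_i$ as in Section \ref{centre}, where $M_i$ is a non-compact Harnack manifold and $U_i$ is uniform in $M_i$. These are the hypotheses (H1) and (H2) of \cite{DS}.
\item[(Z)] $E_i=(0,\infty)\times\Sigma_i$ with the product metric and measure, where $\Sigma_i$ is compact and connected. Moreover $U_i=(0,\infty)\times\Sigma_i^0$, where $\Sigma_i\setminus\Sigma_i^0$ is a closed subset of $\delta\Sigma_i$, possibly empty.
\end{itemize}
Let $d_i$ be the intrinsic distance in $U_i$, and put $|x|=1+d_i(x,o_i)$ for $x\in U_i$.

For type (H) we use the theorem of Gyrya and Saloff-Coste \cite[Theorems 5.9 and 5.11]{GyS}, as in \cite[Section 2.3]{DS}. It says that $U_i$ has a positive harmonic function $u_i$ vanishing along $\partial U_i$, that $\tV_i(y,R)=\int_{\{d_i(y,\cdot)<R\}}u_i^2\,d\mu$ is doubling, and that
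\begin{equation}\label{GyS}
p_U(t,x,y)\asymp\frac{u_i(x)u_i(y)}{\tV_i(y,\sqrt t)}\,e^{-cd_i(x,y)^2/t},\qquad t>0,\quad x,y\in U_i .
\end{equation}
Put $\tV_i(R)=\tV_i(o_i,R)$. If such an end is present, then $\lambda_0=0$.

For type (Z), let $\lambda_i\ge\lambda_0$ and $\phi_i>0$ be the first eigenvalue and eigenfunction of $\Sigma_i^0$, and put $\kappa_i=\sqrt{\lambda_i-\lambda_0}$. Write $x=(r,\omega)$, take $o_i$ at $r=1$, and take $K^*\supset(0,2]\times\Sigma_i$. By Lemma \ref{BHP} and the eigenfunction expansion, the heat kernel of $\Sigma_i^0$ is comparable to $e^{-\lambda_is}\phi_i(\omega)\phi_i(\omega')$ for $s\ge1/16$. So, for these $s$,
\begin{equation}\label{cyl}
\bar p_U(s,x,x')\approx\phi_i(\omega)\phi_i(\omega')\,e^{-\kappa_i^2s}\,\frac{1-e^{-rr'/s}}{\sqrt s}\,e^{-(r-r')^2/4s}.
\end{equation}
If $\kappa_i=0$, put $u_i(x)=r\phi_i(\omega)$ and $\tV_i(R)=R^3$.

Call an end \emph{thin} if it is of type (Z) with $\kappa_i>0$, and \emph{wide} otherwise. Let $\tV_0$ be the minimum of the $\tV_i$ over the wide ends. For $x$ in a wide end $U_i$, put
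\[
H(x,t)=\frac{|x|^2}{\tV_i(|x|)}+\Big(\int_{|x|^2}^t\frac{ds}{\tV_i(\sqrt s)}\Big)_+ .
\]
Define $a_x,a'_x,D_x$, which also depend on $t$, by the following table. Here $C_0$ is a large fixed constant.
\[
\begin{array}{l|c|c|c}
\text{position of }x&a_x&a_x'&D_x\\ \hline
K^*&u_0(x)&0&0\\
U_i\setminus K^*\text{, wide}&u_i(x)H(x,t)&u_i(x)/\tV_i(\sqrt t)&|x|\\
U_i\setminus K^*\text{, thin, }t\ge C_0r&\phi_i(\omega)e^{-\kappa_ir}&0&0\\
U_i\setminus K^*\text{, thin, }t<C_0r&\phi_i(\omega)&0&r
\end{array}
\]

\begin{thm}\label{explicit}
Under these hypotheses, for all $t\ge1$ and $x,y\in\Omega$,
\begin{multline*}
e^{\lambda_0t}p(t,x,y)\asymp\bar p_U(t,x,y)\\
+\Big[\gamma(t)\,a_xa_y+\Gamma(t)\big(a'_xa_y+a_xa'_y\big)\Big]\exp\Big(-c\,\frac{D_x^2+D_y^2}t\Big).
\end{multline*}
The first term is given by \eqref{GyS} or \eqref{cyl}, and vanishes unless $x,y$ lie in the same end. If there is no wide end, then $\gamma\approx1$ and $\Gamma(t)\approx t$. Otherwise
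\[
\gamma(t)\approx\frac{\Gamma(t)^2}{\tV_0(\sqrt t)},\qquad
\Gamma(t)\approx\begin{cases}1,&L\text{ non-parabolic},\\ \big(\int_t^\infty ds/\tV_0(\sqrt s)\big)^{-1},&L\text{ parabolic}.\end{cases}
\]
\end{thm}

When all ends are of type (H) and $\partial\Omega\ne\emptyset$, we have $\Gamma\approx1$. The result is then the estimate of \cite[Theorem 4.4]{DS}, written with the $u_i$ in place of a global harmonic function.

\begin{proof}
\emph{Step 1 (The functions $\gamma$ and $\Gamma$):} By \eqref{GyS} and \eqref{cyl}, $\nu_i(t)\approx1/\tV_i(\sqrt t)$ for a wide end, and $\nu_i(t)\le Ce^{-ct}$ for a thin end.

Suppose all ends are thin. If $L$ were non-parabolic, $\gamma$ would decay exponentially by Theorem \ref{central}(i). Then (L1) would give $L\ge c>0$, contradicting $\lambda_*=\lambda_0$. So $L$ is parabolic. Since $m\approx1$ and $\psi(t)\approx1/t$, Theorem \ref{central}(ii) gives $\gamma\approx1$.

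Suppose there is a wide end, so that $\nu(t)\approx1/\tV_0(\sqrt t)$. The non-parabolic case is Theorem \ref{central}(i). If $L$ is parabolic and $\lambda_0>0$, then all ends are cylinders, $\nu(t)\approx t^{-3/2}$, and Theorem \ref{central}(ii) gives $\gamma(t)\approx t^{-1/2}$. If $L$ is parabolic and $\lambda_0=0$, then (*) forces $\partial\Omega=\emptyset$, because a hypersurface has positive capacity. In that case Theorem \ref{additive} applies, with $M_i=[-1,\infty)\times\Sigma_i$ for the cylinders. It gives $\gamma\approx\Gamma^2\nu$ and
\[
\int_t^\infty\nu\approx\sum_i\int_t^\infty\frac{\gamma_i}{\Gamma_i^2}=\sum_i\frac1{\Gamma_i(t)}\approx\frac1{\Gamma(t)} .
\]
In every case $\gamma(2t)\approx\gamma(t)$, and so $\gamma/\Gamma$ decays at most polynomially.

\emph{Step 2 (The measures $q_x$):} We claim that, for $t\ge1$,
\begin{equation}\label{entr}
\begin{aligned}
q_x([0,2t])&\le Ca_xe^{-cD_x^2/t},\\
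q_x([0,t/8])&\ge ca_xe^{-CD_x^2/t},\\
q_x(s)&\le C\big(a'_x+a_x\gamma(t)/\Gamma(t)\big)e^{-cD_x^2/t}&&(t/3\le s\le2t),\\
q_x(s)&\ge ca_x'e^{-CD_x^2/t}&&(t/4\le s\le t).
\end{aligned}
\end{equation}
For $x\in K^*$ this is trivial. For $x\notin K^*$, the Harnack inequality gives $q_x(s)\le Cq_x(s+\frac1{16})$. So the times $s<1/16$ may be ignored in the integrals.

In a wide end, \eqref{GyS} or \eqref{cyl} gives
\[
q_x(s)\asymp\frac{u_i(x)}{\tV_i(\sqrt s)}\,e^{-c|x|^2/s},\qquad s\ge1/16 .
\]
The last two lines of \eqref{entr} follow by doubling. For the first line, use $e^{-c|x|^2/s}\le e^{-c|x|^2/4t}e^{-c|x|^2/2s}$ and split the integral at $s=|x|^2$. By doubling, the part $s\le|x|^2$ contributes at most $C|x|^2/\tV_i(|x|)$. For the second line, integrate over $[|x|^2/16,t/8]$ if $|x|^2\le t$, and over $[t/16,t/8]$ if $|x|^2>t$.

In a thin end, \eqref{cyl} compares the total mass of $q_x$ with $\phi_i(\omega)$ times the Green function of $-\partial_r^2+\kappa_i^2$ on the half-line at $(r,1)$. That Green function equals $\kappa_i^{-1}e^{-\kappa_ir}\sinh\kappa_i$, so the mass is comparable to $\phi_i(\omega)e^{-\kappa_ir}$. Also $q_x(s)\le C\phi_i(\omega)e^{-\kappa_i^2s}$. Let $t\ge C_0r$ with $C_0$ large. Then $[0,t/8]$ carries at least half of the mass, and $q_x(s)\le Ca_xe^{-ct}$ for $s\ge t/3$. This gives \eqref{entr}. If instead $t<C_0r$, then $t\le C_0^2r^2/t$. The Gaussian factor in \eqref{cyl} then absorbs all powers and exponentials of $t$, and \eqref{entr} follows again.

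\emph{Step 3 (Convolution):} We have
\[
(q_x*\gamma*q_y)(t')=\iint_{s+s'\le t'}\gamma(t'-s-s')\,q_x(ds)\,q_y(ds') .
\]
For $t'=t+\frac12$, one of the three times $t'-s-s'$, $s$, $s'$ is at least $t/3$. Bound the corresponding factor by its supremum and integrate the other two. By \eqref{entr} this gives the upper bound.

For $t'=t-\frac12\in[t/2,t]$, the region $s,s'\le t/8$ produces the term $\gamma(t)a_xa_y$. In the region where $s'\le t/8$ and $t'-s-s'\le t/8$, we have $s\in[t/4,t]$. This region produces $\Gamma(t)a_x'a_y$, and the last term follows by symmetry. Now apply Theorem \ref{gluing}.
\end{proof}

\section{Examples}\label{exs}

\begin{example}
Let $\Omega$ be a planar domain whose ends are cones and half-strips, with Dirichlet or Neumann condition on each side. For a cone of aperture $\alpha>0$ and large $R$, the function $\tV_i(R)$ is comparable to $R^{2+2\pi/\alpha}$, $R^{2+\pi/\alpha}$ or $R^2\log^2R$, according as two, one or none of the sides are Dirichlet. A Neumann half-strip has $\tV_i(R)=R^3$.

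Suppose that one of these ends is present, together with a Dirichlet half-strip $(0,\infty)\times(0,l)$. Then $p(t,o,o)\approx1/\tV_0(\sqrt t)$. For $x=(r,\omega)$ in that half-strip, outside $K^*$, and $t\ge C_0r$,
\[
p(t,o,x)\approx\frac{e^{-\pi r/l}\sin(\pi\omega/l)}{\tV_0(\sqrt t)} .
\]
\end{example}

\begin{example}
If all ends are half-cylinders, Theorem \ref{explicit} gives
\[
p(t,o,o)\approx t^{-a}e^{-\lambda_0t},\qquad a\in\{0,\tfrac12,\tfrac32\}.
\]
With Dirichlet condition everywhere, the three values occur respectively for a strip with a large disc attached, for a straight strip, and for a half-strip.

In the first of these domains take $\lambda_*=0$, and let the strip have width $l$. Then $\gamma(t)\approx e^{-\lambda_0t}$, where $\lambda_0$ is as small as we like if the disc is large, while $\nu(t)\approx t^{-3/2}e^{-\pi^2t/l^2}$. So the change of time scale in Theorem \ref{central}(i) cannot be removed.

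The second term in Theorem \ref{central}(ii) cannot be removed either. On the line with weight $e^{-|r|}$, smoothed near $0$, we have $\gamma\approx1$, while $\nu$ decays exponentially.
\end{example}

\begin{example}
Section 3.3 of \cite{GIS2} constructs a sum of two parabolic Harnack manifolds with $h_1(r)\approx h_2(r)\approx\log\log r$. One volume function is comparable to $r^2\log r$, and the other oscillates between $r^2$ and $r^2\log r$. The matching lower bound is left open there.

Corollary \ref{GIS} gives $p(t,o,o)\approx1/\min_iV_i(\sqrt t)$. Thus the smaller end decides, in contrast with the parabolic cases of \cite{GIS1,GIS3}. Along a sequence of times, $p(t,o,o)$ exceeds $1/\mu(B(o,\sqrt t))$ by a factor of order $\log t$.
\end{example}

\begin{example}
Theorem \ref{additive} does not use Gaussian bounds, so it applies to fractal-like summands. Suppose $\gamma_i(t)\approx t^{-b_i}$ with $0<b_i\ne1$. Then $p(t,o,o)\approx t^{-\max_ib_i}$ if all $b_i<1$, and $p(t,o,o)\approx t^{-1-\min_i|b_i-1|}$ otherwise.
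\end{example}

\appendix

\section{Local estimates}\label{local}

For compact $S\subset M$ put $\|v\|_S=\sup_{S\cap\Omega}|v|+\|\nabla v\|_{L^2(S)}$. A \emph{solution} is a local weak solution of $\partial_tv=\Delta v+bv$, for a fixed bounded function $b$, that vanishes along $\partial\Omega$. The last condition means that $\xi v(t,\cdot)\in W_0^1(\Omega)$ for every Lipschitz cutoff $\xi$ supported in the region considered.

If a pole $y$ lies outside an open set $O$, each of our kernels, extended by zero to negative times, is a solution in $\mathbb R\times O$. In arguments involving poles, one may replace the point masses by non-negative functions in $C_c^\infty(M^\bullet)$. The inequalities are linear in these functions and pass to the limit by continuity.

\begin{lem}\label{carleson}
Let $O\subset M$ be open and connected, $S\subset O$ compact, $z_0\in O\cap M^\bullet$, and $\tau\le t'-t\le1/\tau$ for some $\tau>0$. Every solution $v\ge0$ in $(t-\tau,t'+\tau)\times O$ satisfies
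\[
\|v(t,\cdot)\|_S\le C_\tau v(t',z_0).
\]
If $S\subset M^\bullet$, then also $v(t,z_0)\le C_\tau\inf_Sv(t',\cdot)$.
\end{lem}

\begin{proof}
The second statement is Moser's interior Harnack inequality, chained in the connected set $O\cap M^\bullet$.

For the first, let $S'\subset O$ be a compact neighborhood of $S$. Put $I=[t-\tau/2,t+\tau/2]$ and $d(z)=\min\{1,d(z,\delta M)\}$. Since $\delta M$ is Lipschitz, each $z\in S'\cap M^\bullet$ is joined to a fixed compact subset of $O\cap M^\bullet$ by a Harnack chain of at most $C(1+\log(1/d(z)))$ balls with geometrically increasing radii. Taking that subset large makes the total time used by the chain less than $\tau/4$. Hence, for some $\beta>0$,
\[
v(s,z)\le Cd(z)^{-\beta}v(t',z_0)\quad\text{on }I\times(S'\cap M^\bullet).
\]
So $\|v\|_{L^\varepsilon(I\times S')}\le Cv(t',z_0)$ for $\varepsilon=1/(2\beta)$.

Moser's mean value inequality bounds the supremum of $v$ on a smaller cylinder by $C\|v\|_{L^\varepsilon(I\times S')}$, for any $\varepsilon>0$ (see \cite[Section 5.2]{Asp} and \cite{St}). Its proof uses the local Sobolev inequality of $M$ and test functions of the form $\xi^2v\min\{v,j\}^q$. These are admissible because $v$ vanishes along $\partial\Omega$. Finally, testing with $\xi^2v$ bounds $\iint|\nabla v|^2$ on a smaller cylinder, and testing with $\xi^2\partial_tv$ then bounds $\int_S|\nabla v(t,\cdot)|^2d\mu$.
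\end{proof}

We also need a form of Green's identity. Let $\xi$ be bounded and Lipschitz, with $\nabla\xi$ compactly supported. Let $(L',p')$ be $(L,\bar p)$, or let it be $(L_U,\bar p_U)$ if $\xi$ vanishes near $K$. Put $v_s=P_sf$ and $z_s=p'(t-s,x,\cdot)$. If $\xi=1$ near $x$, then
\begin{equation}\label{green}
P_tf(x)=e^{-tL'}(\xi f)(x)+\int_0^t\!\!\int\nabla\xi\cdot(v_s\nabla z_s-z_s\nabla v_s)\,d\mu\,ds .
\end{equation}
Indeed, with $\E$ the form of $L$, the derivative of $\langle\xi v_s,z_s\rangle$ in $s$ is $\E(\xi v_s,z_s)-\E(v_s,\xi z_s)$, and this equals the inner integral.

\begin{lem}\label{BHP}
Let $S\subset M$ be compact and $0<\tau\le1$. Let $v(t,\cdot)=P_tf$, where $f\ge0$ is in $L^2$ or is a point mass. Then, for $t\ge2\tau$ and $x\in S\cap\Omega$,
\[
c_\tau u_0(x)\,v(t-\tau,o)\le v(t,x)\le C_\tau u_0(x)\,v(t+\tau,o).
\]
\end{lem}

\begin{proof}
Let $\xi$ be a compactly supported cutoff equal to $1$ near $S$. Apply \eqref{green} with $L'=L$ on the time interval $[t-\tau,t]$. By Lemma \ref{carleson}, $\|v(s,\cdot)\|_{\supp\xi}\le Cv(t+\tau,o)$ on this interval, and $\sup_{\supp\xi}\bar p(\tau,x,\cdot)\le C\bar p(3\tau,x,o)$.

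Cover $\supp\nabla\xi$ by finitely many connected open sets disjoint from $S$, and choose a point $z_l\in M^\bullet$ in each. For $0<s\le\tau$, the same lemma gives
\[
\|\bar p(s,x,\cdot)\|_{\supp\nabla\xi}\le C\sum_l\bar p(2\tau,x,z_l)\le C\bar p(3\tau,x,o).
\]
Thus $v(t,x)\le C\bar p(3\tau,x,o)\,v(t+\tau,o)$. In the other direction,
\[
v(t,x)\ge\int_{B_0}\bar p(\tau/2,x,z)\,v(t-\tau/2,z)\,d\mu(z)\ge c\,\bar p(\tau/4,x,o)\,v(t-\tau,o).
\]

It remains to see that $\bar p(s,\cdot,o)\approx u_0$ on $S\cap\Omega$ for each fixed $s>0$. For $s<s'$, Lemma \ref{carleson} gives $\bar p(s,x,o)\le C\bar p(s',x,o)$. The upper bound just proved, with $v=\bar p(\cdot,\cdot,o)$ and $3\tau\le s$, gives the converse.
\end{proof}

\section{Connection with earlier results}\label{earlier}

Theorem \ref{gluing} is a variant of the gluing inequalities of \cite[Theorem 3.5]{GS5}, which are stated in terms of hitting probabilities and their time derivatives. The essential new ingredient here is Theorem \ref{central}.

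Earlier upper bounds at a central point come from Faber--Krahn inequalities \cite{GS5,GS6} or, in the parabolic case, from resolvents \cite{GIS1,GIS3}. Our use of resolvents follows the latter papers. The upper bound in \eqref{conj} was known for ends that are regular or subcritical in the sense of \cite{GIS2}. The expression $\nu/\psi^2$ is familiar from renewal theory, where it describes potential densities of subordinators under scaling conditions; see \cite{GLT} and its references.

Proposition \ref{transient} is related to the question, raised in \cite{FKP} and studied in \cite{GP}, whether compactly supported perturbations of subcritical operators have comparable heat kernels. We allow a change of time scale, and we do not answer that question. The rate $t^{-3/2}e^{-\lambda_0t}$ was found for twisted tubes in \cite{GKP}. Lemmas \ref{carleson} and \ref{BHP} are versions of the classical Carleson estimate and boundary Harnack principle \cite{FGS}. The passage from the first to the second has an elliptic precedent in \cite{Aik}.

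Our results have two limits. For a general end, they reduce the problem to the Dirichlet heat kernel of that end, which must be estimated separately. They also concern gluing along a compact set only; for gluing along infinite sets see \cite{DS2}.

\end{document}
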